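\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\USp}{\mathrm{USp}}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
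\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sO}{\mathcal O}
\newcommand{\sY}{\mathcal Y}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\pH}{{}^p\!H}

\begin{document}
\title{Newforms over Function Fields and Classical Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Katz and Sarnak \cite{Ka-Sar1} proved that in many geometric families of $L$-functions over $\F_q$, the zeros are distributed, as $q$ grows, like the eigenvalues of a random element of a compact classical group. They predicted \cite{Ka-Sar2} the same behaviour for families of automorphic forms, cf. also \cite{SST}. The basic example is the family of all newforms on $\PGL_2$ of a given level. There the group should be orthogonal for the standard $L$-function and symplectic for the symmetric square, in agreement with Brumer's conjecture \cite{Br} that the rank of $J_0(N)$ is asymptotic to half its dimension. In this paper, we prove these predictions over function fields, in the limit of large $q$. We treat the newforms on $\PGL_n$ of any conductor of sufficiently large degree, on any curve and in any characteristic. We allow arbitrary Langlands $L$-functions, and show that they are independent up to their root numbers. See Theorem \ref{main}. [Over $\Q$, the predictions are known only for test functions with restricted Fourier support, cf. \cite{ILS}, \cite{Sh-T} and, with a further average over the level, \cite{BCL}, \cite{CLM}. The trace formula by itself meets a similar restriction over function fields.]

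Katz and Sarnak applied Deligne's equidistribution theorem to a local system on the variety which parametrizes the family. Newforms are not the points of a variety. For characters of commutative groups, where the same is true, Katz \cite{Ka-CE} and Forey, Fres\'an and Kowalski \cite{FFK}, building on \cite{GL}, obtained a monodromy group from the convolution of perverse sheaves. Here we obtain one by composing Hecke kernels on a moduli stack of bundles (cf. Theorem \ref{group}). An elementary count gives its low moments (cf. Theorem \ref{moments}), and the theorem of Guralnick and Tiep \cite{GT} on the eighth moment then forces it to be a classical group. In this way finitely many moments determine all the others.

Sawin and Templier \cite{Sa-T} showed that Hecke kernels are pure and perverse if a strong supercuspidal condition is imposed at one place. We impose no such condition, so Eisenstein series are present and our kernels are neither pure nor perverse. We remove the non-tempered spectrum by Whittaker averaging, following Gaitsgory \cite{Ga}, Beraldo \cite{Ber}, and F{\ae}rgeman and Raskin \cite{FR}. To remove the remaining Eisenstein series, and the cusp forms whose $L$-functions have poles, we use a natural transformation which plays the role of a determinant (cf. Theorem \ref{good}). Its construction mixes $!$- and $*$-extensions, as in Beilinson's basic lemma \cite{Be}. The idea of deducing geometric properties of Hecke functors from Lafforgue's theorem comes from \cite{FGV}. Our method says nothing about fixed $q$, and it would be interesting to know the smallest level at which the conclusions hold.

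\section{The families in general}

We fix a finite field $k$ with $q$ elements, a prime $\ell \nmid q$, and an isomorphism $\Ql \cong \C$. The extension of $k$ of degree $m$ is $k_m$. We fix a projective, smooth, geometrically connected curve $X/k$ of genus $g$, an effective divisor $\fn$ on $X$, and an integer $n \ge 2$. We put $G:=\PGL_n$. We also fix nontrivial irreducible representations $V_1,\dots,V_s$ of the dual group $\SL_n$, no two of them isomorphic or dual to each other, and we put
$$V:=V_1\oplus\dots\oplus V_s,\qquad W:=V\oplus \Ad .$$
Implied constants may depend on $n$, $g$, $V$ and $\deg\fn$. As $q$ may be assumed large, we can choose distinct points $x_0,x_1\in X(k)$ outside $\fn$. We put $U:=X\setminus(\fn\cup\{x_0\})$.

Let $\sB$ be the stack of $\PP^{n-1}$-bundles on $X$ equipped with a section over $\fn$. It is smooth of dimension
$$d:=(n^2-1)(g-1)+(n-1)\deg\fn,$$
and has $n$ geometrically connected components. Its $k$-points are the pairs $(\PP(E),\lambda)$, with $E$ a vector bundle and $\lambda$ a line in $E|_\fn$. We give each point $y$ the mass $1/\#\Aut(y)$. Then $L^2(\sB(k))$ is the space of square integrable automorphic forms on $G$ of level $\Gamma_0(\fn)$.

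Denote by $\sF$ the set of cuspidal automorphic representations of $G$ of conductor exactly $\fn$. Each of them contributes one line to $L^2(\sB(k))$, and each cuspidal representation of smaller conductor contributes a space of bounded dimension \cite{JPSS}, \cite{Re}.

Let $\sY\subset\sB$ be the open substack where the largest and smallest Harder--Narasimhan slopes of $E$ differ by at most $n(2g+\deg\fn)$. It is of finite type. We recall the following fact \cite{Ha}.

\begin{lem}\label{harder}
Every cusp form is supported in $\sY(k)$.
\end{lem}
\begin{proof}
Outside $\sY$, two consecutive slopes differ by more than $2g+\deg\fn$. For the corresponding subbundle $E_1\subset E$, Serre duality gives $\mathrm{Ext}^1(E/E_1,E_1(-\fn))=0$. So the value of any form at this point equals the value of one of its constant terms.
\end{proof}

The Hecke operators at the places outside $\fn$ are commuting normal operators on $L^2(\sB(k))$. By \cite{MW1}, \cite{MW2} and \cite{La}, each point of their joint spectrum is given by the Frobenius classes of a lisse Weil sheaf on $X\setminus\fn$ of the form
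$$\sigma=\bigoplus_i\sigma_i\otimes\Big(\Ql\big(\tfrac{r_i-1}2\big)\oplus\Ql\big(\tfrac{r_i-3}2\big)\oplus\dots\oplus\Ql\big(\tfrac{1-r_i}2\big)\Big).$$
Here $\sigma$ has rank $n$ and trivial determinant, and the $\sigma_i$ are irreducible, pure of weight zero, with bounded Swan conductors. We call $\sigma$ \emph{tempered} if all $r_i=1$. We call it \emph{regular} if it is tempered and $W(\sigma)$ has no nonzero geometric invariants. Because $W$ contains $\Ad$, a regular $\sigma$ is geometrically irreducible, so it occurs only in the cuspidal spectrum. Let $\Pi$ be the projector onto the regular part of $L^2(\sB(k))$, and let $I$ be multiplication by the characteristic function of $\sY(k)$. By Lemma \ref{harder}, $\Pi\le I$.

We will use two kinds of Hecke operators. The first, $h$, has eigenvalue
$$h(\sigma):=\prod_{i\ne j}(1-q^{-1}t_i/t_j),$$
where $t_1,\dots,t_n$ are the eigenvalues of $\Frob_{x_0}$ on $\sigma$. Thus
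\begin{equation}\label{h}
h(\sigma)=1+O(1/q)\ \text{ if $\sigma$ is tempered},\qquad h(\sigma)=0\ \text{ otherwise}.
\end{equation}
The second, for $R$ a representation of $\SL_n$ and $j\ge1$, has eigenvalue
$$p_{R,j}(\sigma):=-q^{-j/2}\sum_{x\in U(k_j)}\Tr(\Frob_{x,k_j}|R(\sigma)).$$

Suppose that $\sigma$ is tempered and that $R(\sigma)$ has no geometric invariants. Let $\Theta_R$ be the semisimple conjugacy class of $q^{-1/2}\Frob$ on $H^1$ of the middle extension of $R(\sigma)$ to $X_{\overline k}$. By Deligne \cite{De-Weil II} it is unitary, and
$$L(z,\sigma,R)=\det(1-q^{1/2-z}\Theta_R).$$
The remaining eigenvalues of $q^{-1/2}\Frob$ on $H^1_c(U_{\overline k},R(\sigma))$ have absolute value at most $q^{-1/2}$. Hence
\begin{equation}\label{ptheta}
p_{R,j}(\sigma)=\Tr(\Theta_R^j)+O(q^{-1/2}).
\end{equation}

\section{The candidate symmetry groups}

For a regular $\pi\in\sF$, write $\Theta_i(\pi):=\Theta_{V_i}$. If it has size $N_i$, then by Poincar\'e duality it is a conjugacy class in the group
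$$K_i:=\begin{cases}\Or(N_i)&\text{if $V_i$ is symplectic,}\\ \USp(N_i)&\text{if $V_i$ is orthogonal,}\\ \Un(N_i)&\text{if $V_i$ is not self dual.}\end{cases}$$
Our main result is the following.

\begin{thm}\label{main}
Given $n$, $g$ and $V$, there is an integer $\delta$ such that, for every $k$, every $X/k$ of genus $g$ and every $\fn$ with $\deg\fn\ge\delta$, the following statements hold.
\begin{itemize}
\item[(1)] We have $\#\sF=nq^d(1+O(q^{-1/2}))$. There are bounded integers $N_1,\dots,N_s$ such that the set $\sF^\circ$ of regular $\pi\in\sF$ for which each $\Theta_i(\pi)$ has size $N_i$ contains all but $O(q^{d-1/2})$ elements of $\sF$.
\item[(2)] Let $\xi_i$ be an irreducible character of $K_i$, for $1\le i\le s$. If some $\xi_i$ has degree greater than one, then
$$q^{-d}\sum_{\pi\in\sF^\circ}\ \prod_{i=1}^s\xi_i(\Theta_i(\pi))=O_{\xi_1,\dots,\xi_s}(q^{-1/2}).$$
\item[(3)] If $n=2$, the root numbers of the standard $L$-functions satisfy
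$$q^{-d}\sum_{\pi\in\sF}\epsilon(\pi)=O(q^{-1/2}).$$
\end{itemize}
The implied constants do not depend on $k$, and depend on $X$ and $\fn$ only through $g$ and $\deg\fn$.
\end{thm}

For the standard representation, the Euler--Poincar\'e formula gives $N_i=n(2g-2)+\deg\fn$. So Weyl's criterion yields the following.

\begin{cor}\label{gl2}
Let $n=2$. Fix $g$, and fix a sufficiently large value of $\deg\fn$. As $q\to\infty$ through any prime powers, with any $X$ and $\fn$, the classes $\Theta_{\std}(\pi)$ become equidistributed in $\Or(4g-4+\deg\fn)$. In particular, the proportion of $\pi\in\sF$ whose $L$-function has order $r$ at the centre tends to $1/2$ for $r=0$ and for $r=1$.
\end{cor}

We also obtain the analogue of Brumer's conjecture.

\begin{cor}\label{brumer}
Let $J_0(\fm)$ be the Jacobian of the Drinfeld modular curve of level $\fm\in\F_q[t]$, where $\deg\fm$ is fixed and sufficiently large. As $q\to\infty$, the analytic rank of $J_0(\fm)$ over $\F_q(t)$ is $(\frac12+o(1))\dim J_0(\fm)$.
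\end{cor}

\begin{rmk}
When $V_i$ is orthogonal, for instance an even symmetric power for $\PGL_2$, statement (2) is full equidistribution in $\USp(N_i)$. In the other cases it leaves open only the distribution of $\det\Theta_i$, which we determine only in the case (3).
\end{rmk}

\section{Basic facts about $\sB$}

In this section we show that few points of $\sY$ have automorphisms with poles of bounded degree. Here $\fn$ is arbitrary.

\begin{lem}\label{quad}
Let $\sO_v$ be a complete discrete valuation ring with residue field of size $q_v$. Let $f\in\sO_v[z_1,\dots,z_r]$ have degree at most two, and at least one unit coefficient. For $e>0$, the set of $z\in\sO_v^r$ with $v(f(z))\ge e$ has measure $O_r(q_v^{-e/2^r})$.
\end{lem}
\begin{proof}
For $r=1$, the set meets at most two classes modulo the $\lceil e/2\rceil$'th power of the maximal ideal. Otherwise Lagrange interpolation would show that no coefficient is a unit. In general, expand $f$ in powers of $z_r$, and choose a coefficient $f_1(z_1,\dots,z_{r-1})$ which itself has a unit coefficient. Where $v(f_1)\ge e/2$, use induction. Elsewhere use the case $r=1$, with $e/2$ in place of $e$.
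\end{proof}

For $b\ge0$ and $y=(\PP(E),\lambda)$, consider the maps $E\to E\otimes L$, with $L$ a line bundle of degree at most $b$, which are invertible generically and along $\fn$, and which fix $\lambda$. Let $a_b(y)$ be the number of nontrivial automorphisms of the generic fibre of $\PP(E)$ induced by such maps. Put
$$M_b:=\sum_{y\in\sY(k)}a_b(y)/\#\Aut(y).$$

\begin{thm}\label{count}
There is a constant $c=c(n,g,b)$, independent of $\fn$, such that
$$M_b=O_b(q^{\,d+c-2^{-n}\deg\fn}).$$
\end{thm}
\begin{proof}
We write $c_1,c_2$ for constants depending only on $n,g,b$.

A bundle splits wherever consecutive Harder--Narasimhan slopes differ by more than $2g-2$. Up to twists by $\sO(x_0)$, the resulting summands lie in a bounded family which depends only on $n$ and $g$. So $O(q^{c_1})$ bundles $\PP(E)$ occur in $\sY(k)$. There are $O(q^g)$ choices of $L$, since $0\le\deg L\le b$.

Fix $E$ and $L$, and put $S:=H^0(\mathcal End(E)\otimes L)$. Since $L$ embeds in $\sO((b+g)x_0)$, we have $\#S\le q^{c_2}\#\End(E)$. A proportion at least $4^{-n}$ of the algebra $\End(E)$ consists of units, so $\#S=O(q^{c_2}\#\Aut(E))$. Each automorphism of the generic fibre which we count comes from at least $q-1$ elements of some $S$, and $\#\Aut(\PP(E))\ge\#\Aut(E)/(q-1)$. The number of lines $\lambda$ is $O(q^{d+n^2})$. Hence it suffices to show that the proportion of pairs $(\gamma,\lambda)$, with $\gamma\in S$, such that $\gamma$ is not scalar and fixes $\lambda$, is $O(q^{2g-2^{-n}\deg\fn})$.

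For $\gamma$ not scalar, let $\fm\le\fn$ be the largest divisor modulo which $\gamma$ is scalar. There are $O(1)$ possible $\fm$. Put $\sE:=(\mathcal End(E)/\sO)\otimes L$. If $\fm$ occurs, then $H^0(\sE(-\fm))\neq0$. The multiplication map
$$H^0(\sO(\fm))\times H^0(\sE(-\fm))\to H^0(\sE)$$
has no zero divisors over $\overline k$. So Hopf's lemma and Riemann--Roch give
$$h^0(\sE)\ge h^0(\sE(-\fm))+\deg\fm-g.$$
The cokernel of $S\to H^0(\sE)$ has dimension at most $h^1(L)\le g$. Therefore the proportion of $\gamma\in S$ which give $\fm$ is at most $q^{2g-\deg\fm}$.

Let $v$ be a place at which $\fn$ and $\fm$ have multiplicities $e>e'$. Locally $\gamma$ is a scalar plus $\varpi^{e'}\gamma'$, with $\varpi$ a uniformizer and $\gamma'$ not scalar modulo $\varpi$. If a vector $z$ spans a fixed line, then all the quadratic forms $(\gamma'z)_iz_j-(\gamma'z)_jz_i$ vanish modulo $\varpi^{e-e'}$. One of these forms has a unit coefficient. By Lemma \ref{quad}, $\gamma$ fixes a proportion $O(q^{-2^{-n}(\deg\fn-\deg\fm)})$ of the lines $\lambda$. Multiplying the two proportions gives the result.
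\end{proof}

By Lang--Weil, the mass of $\sY(k)$ is $O(q^d)$, and is $nq^d(1+O(q^{-1/2}))$ if $\fn\ne0$. The number of isomorphism classes in $\sY(k)$ exceeds the mass by at most $M_0$. From now on $\deg\fn$ is large in terms of $n$, $g$ and $V$. In particular $M_0=O(q^{d-1})$. Applying Theorem \ref{count} and Lemma \ref{harder} at each smaller level, we see that the oldforms span a space of dimension $O(q^{d-1})$.

\section{The low moments of the family}

Define a positive measure $\mu$ on the spectrum by
$$\mu(f):=\Tr(If)/(nq^d).$$
On the cuspidal spectrum, $nq^d\mu$ is counting measure with multiplicities, by Lemma \ref{harder}. We write $\E$ for the integral against $\mu$ over the regular $\sigma$.

\begin{thm}\label{moments}
Up to errors $O(q^{-1/2})$, we have the following.
\begin{itemize}
\item[(1)] The measure $\mu$ has total mass $1$, and gives mass $0$ to the irregular $\sigma$.
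\item[(2)] Under $\E$, the joint moments of order at most $300$ of the $\Tr\Theta_i$ are those of independent standard Gaussian variables, real if $V_i$ is self dual and complex if not.
\item[(3)] $\E\Tr(\Theta_i^2)$ is $1$ if $V_i$ is symplectic, and $-1$ if $V_i$ is orthogonal.
\end{itemize}
\end{thm}
\begin{proof}
Let $f$ be one of finitely many fixed monomials in $h$, the $p_{R,j}$ and their adjoints. As a function on the adelic group, $f$ is bounded by a fixed power of $q$, and is supported on modifications of bounded degree. Summing its kernel over the diagonal of $\sY(k)$, we get
$$\Tr(If)=f(1)\cdot\mathrm{mass}(\sY(k))+O(\|f\|_\infty M_b)$$
for a fixed $b$. By Theorem \ref{count}, the error is $O(q^{d-1})$.

The value $f(1)$ is the integral of the eigenvalue of $f$ against the product of the local Plancherel measures. By \cite{Mac}, the measure at $v$ has density $1+O(1/q_v)$ with respect to Haar measure on the conjugacy classes of $\mathrm{SU}(n)$. So if $R$ has no invariants, the places of degree $j$ contribute to $p_{R,j}$ a normalized sum of $O(q^j)$ bounded independent variables, each of mean $O(q^{-j})$. The places of smaller degree contribute $O(1)$. Thus the moments in question are bounded. By Schur orthogonality, those of the $p_{V_i,1}$ are the Gaussian ones, up to $O(q^{-1/2})$. The mean of $p_{V_i,2}$ comes from the places of degree one, and is minus the Frobenius--Schur indicator of $V_i$, with the same error.

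Taking $f=1$ and $f=h$, and using \eqref{h}, we get the total mass, and see that the non-tempered $\sigma$ have mass $O(q^{-1/2})$. Suppose $\sigma$ is tempered and $W(\sigma)$ has $r\ge1$ independent geometric invariants. Then
$$p_{W,j}(\sigma)=-q^{j/2}(z_1^j+\dots+z_r^j)+O(1),\qquad |z_i|=1.$$
By Newton's identities, one of the first $r$ power sums is bounded away from zero. Since $\mu(|p_{W,j}|^2)=O(1)$ for $j\le\dim W$, these $\sigma$ have mass $O(1/q)$. This proves (1).

For (2) and (3), we apply the computation to $hf$ and $|f|^2$. The non-tempered $\sigma$ contribute nothing to $\mu(hf)$. By Cauchy--Schwarz, the tempered irregular $\sigma$ contribute $O(q^{-1/2})$. We conclude by \eqref{h} and \eqref{ptheta}.
\end{proof}

Together with the bound on oldforms, this gives the asserted size of $\sF$, and shows that all but $O(q^{d-1/2})$ of its members are regular.

\section{Basic facts about Hecke functors}

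In this section and the next two, $(k,X,\fn)$ is fixed. We consider functions and operators over $k_m$, with $q$ replaced by $q^m$, as $m\to\infty$.

Let $Z$ be a product of copies of $\sB$ and $U$. We work with mixed complexes on $\sB\times Z$, with integer weights, which are constructible on each open substack of finite type. For perverse sheaves and weights on stacks, see \cite{BBD}, \cite{LO}, \cite{Sun1}, \cite{Sun2}. We write $\langle a\rangle:=[a](a/2)$, and $t_K$ for the trace function of $K$. The \emph{constituents} of $K$ are the simple subquotients of its perverse cohomology sheaves. For $K$ of weights $\le0$, we put
$$\tau K:=\text{the weight zero quotient of }\pH^0K.$$
This sheaf is geometrically semisimple.

By $\Hom$ we mean morphisms over $\overline k$. A morphism which lies in a Frobenius-stable subspace $M\subset\Hom(K,K')$ of weight zero is a component of the map $M\otimes K\to K'$, which is defined over $k$. So we may apply $\tau$ to it. This covers all morphisms between pure perverse sheaves of weight zero.

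\begin{lem}\label{orth}
Let $F,F'$ be perverse of weights $\le0$ on an open substack $\Omega$ of finite type. Then on $\Omega(k_m)$ we have
$$\langle t_F,t_{F'}\rangle=\Tr(\Frob^m|\Hom(\tau F',\tau F))+o(1).$$
In particular, $\limsup_m|\langle t_F,t_{F'}\rangle|=\dim\Hom(\tau F',\tau F)$.
\end{lem}
\begin{proof}
This is the orthogonality relation of \cite[1.7, 1.8]{Ka-MMP}. Adding a deep level structure presents $\Omega$ as the quotient of an algebraic space by a connected affine group, and we may pull back to that space. By d\'evissage and twisting, we may assume that $F$ and $F'$ are pure of weight zero. Then $\overline{t_{F'}}$ is the trace function of the Verdier dual $DF'$. The complex $R\Gamma_c(F\otimes DF')$ has weights $\le0$. It is dual to $R\Hom(F,F')$, so it lies in degrees $\le0$. Hence only degree zero contributes in the limit, and there all eigenvalues have absolute value one.
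\end{proof}

Suppose $F$ is perverse of weights $\le 0$ on $\sB\times Z$, and $\tau F$ has finite length. Choose $\Omega$ meeting the supports of all constituents of $\tau F$. The \emph{class} $[F]$ is the sequence of functions $t_F1_{\Omega(k_m)}$, taken modulo sequences whose $L^2$ norms tend to zero. By Lemma \ref{orth}, it does not depend on $\Omega$, and $[F]=[\tau F]$.

We now recall the Hecke functors in the variable $\sB$, cf. \cite{MV} and \cite[\S1]{La-V}. Each representation $R$ of $\SL_n$ gives a functor $H_R$ on complexes on $\sB\times Z\times U$, with $H_RH_{R'}=H_{R\otimes R'}$. It also gives a functor $H_{R,x_1}$ on complexes on $\sB\times Z$. These preserve purity and commute with Verdier duality. For a complex $M$ on $U$, put
$$T_{R,M}F:=\pr_!\big(H_R(F\boxtimes\Ql)\otimes M\big),\qquad \pr:\sB\times Z\times U\to\sB\times Z.$$
All these functors commute with pullback, tensor product and $!$-pushforward in $Z$. By fusion they commute with each other, naturally in $R$ and $M$ and compatibly with tensor products. In particular the symmetric group $S_a$ acts on $T_{R,M}^a$, and we can form Schur functors such as $\Lambda^aT_{R,M}$.

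By the Satake isomorphism and the Lefschetz formula, $\Lambda^aT_{R,M}$ acts on trace functions as the Hecke operator with eigenvalue
$$\Tr\big(\Frob\,|\,\Lambda^aR\Gamma_c(U_{\overline k},R(\sigma)\otimes M)\big).$$
[For even $n$, the perverse shift replaces $\sigma$ by its twist by $(-1)^{\deg}$. We absorb this by changing the sign of all trace functions on the components of odd degree.]

These functors are local: the restriction of the output to an open substack of finite type depends only on the restriction of the input to a larger one. This has the following consequence.

\begin{lem}\label{class}
Let $\Phi$ be a local functor which acts on trace functions by operators $\phi$ whose norms are bounded independently of $m$. Let $F$ be pure perverse of weight zero and of finite length. If $\Phi F$ is perverse of weights $\le0$, then $\tau\Phi F$ has finite length, and $[\Phi F]=\phi[F]$.
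\end{lem}
\begin{proof}
For each $\Omega$ we have $t_{\Phi F}1_\Omega=1_\Omega\phi(t_F1_{\Omega'})$ with $\Omega'$ large. So Lemma \ref{orth} bounds the length of $\tau\Phi F|_\Omega$ independently of $\Omega$. The same identity gives the class.
\end{proof}

Hecke operators are not uniformly bounded, because of the non-tempered spectrum. We correct this as follows. Let $\sB'\to\sB$ be the $G$-torsor of trivializations of the fibre at $x_0$. The definitions and lemmas above apply to $\sB'$ as well.

\begin{lem}\label{av}
There is a local functor $\Av$ from complexes on $\sB\times Z$ to complexes on $\sB'\times Z$ which is $t$-exact, preserves purity, and commutes with the Hecke functors on $U$ and with the operations in $Z$. It acts on trace functions by an operator $A$ such that $A^*A=c_mh$, for scalars $c_m\to1$.
\end{lem}
\begin{proof}
Consider the affine Grassmannian at $x_0$. Fix a generic additive character of the pro-unipotent Iwahori subgroup which is trivial on the first congruence subgroup. For $\lambda$ strictly dominant, let $\Delta_\lambda$ be the extension by zero of the resulting rank one local system on the orbit of $\varpi^\lambda$, normalized to be perverse of weight zero there. These orbits are affine spaces. Let $\rho$ be the half sum of the positive coroots. By \cite[\S3]{BGMRR}, the extension $\Delta_\rho$ is clean, and $\Delta_\rho*\mathrm{IC}_\lambda\cong\Delta_{\lambda+\rho}$ for $\lambda$ dominant.

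Let $\Av$ be the Hecke transform at $x_0$ with kernel $\Delta_\rho\langle\dim G\rangle$. It consists of a smooth pullback, a rank one twist, and a pushforward along an affine morphism. By cleanness, the $!$- and $*$-pushforwards agree. So $\Av$ is $t$-exact and preserves purity. It commutes with Hecke functors at other points.

The operator $A^*A$ is a spherical Hecke operator at $x_0$. The trace functions of the $\Delta_{\lambda+\rho}$ are orthonormal. So, up to the factor $\#G(k_m)q^{-m\dim G}$, the irreducible characters of $\mathrm{SU}(n)$ are orthonormal for $A^*A$ times Plancherel measure. This measure is therefore Haar measure. By \cite{Mac}, the density of Haar measure with respect to Plancherel measure is $h$, up to a scalar which tends to $1$.
\end{proof}

Let $\jmath:U\setminus\{x_1\}\to U$ be the inclusion, and put
$$T_R:=T_{R,\Ql\langle1\rangle},\qquad \widetilde T_R:=T_{R,\,R\jmath_*\Ql\langle1\rangle}.$$
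The functor $T_R$ preserves upper bounds on weights, and acts on functions as $p_{R,1}$.

Because $U$ is an affine curve, $\pr_!$ sends a perverse sheaf $P$ to a complex in perverse degrees $0$ and $1$. By \cite[4.2.6]{BBD},
\begin{equation}\label{const}
\pr^*(\pH^1\pr_!P)[1](1)\ \text{ is the largest quotient of $P$ coming from the base.}
\end{equation}

\begin{lem}\label{exact}
The functors $\Av H_R$, $\Av H_{R,x_1}$ and $\Av\widetilde T_R^{\,a}$ are $t$-exact.
\end{lem}
\begin{proof}
It suffices to treat a simple $F$ of weight zero. Then $\Av H_RF$ is pure of weight zero. By \eqref{h}, the operator $A$ kills the non-tempered spectrum. So the trace function of $\Av H_RF$ has bounded norm on each open substack of finite type. Its $\pH^i$ is pure of weight $i$, so Lemma \ref{orth}, applied to the highest one, shows that $\pH^i=0$ for $i>0$. Applying this to $DF$, with the inverse additive character, gives $\pH^i=0$ for $i<0$. The same argument works for $H_{R,x_1}$.

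Next, the sheaf $\Av H_R(F\boxtimes\Ql\langle1\rangle)$ is pure and perverse. Let $P$ be one of its geometrically simple summands. We must show that $\pr_!(P\otimes R\jmath_*\Ql)$ is perverse. If $P$ comes from the base, this holds because $R\Gamma_c(U,R\jmath_*\Ql)$ lies in degree one. If not, then $\pr_!P$ is perverse by \eqref{const}. The cone of $\pr_!P\to\pr_!(P\otimes R\jmath_*\Ql)$ is geometrically a summand of $\Av H_{R,x_1}F$, so it too is perverse.

Thus $\widetilde T_R$ is exact modulo the sheaves killed by $\Av$. It preserves the complexes killed by $\Av$, so the same is true of its powers.
\end{proof}

For $R$ of dimension $r$ and $j\ge0$, put
$$E_{R,j}:=(\Lambda^{r+j}\widetilde T_R)(r/2).$$
Let $f_{R,j}$ be the corresponding Hecke operator. The functor $\Av E_{R,j}$ is $t$-exact.

\begin{lem}\label{theta}
We have the following two results.
\begin{itemize}
\item[(1)] There is a natural transformation $\theta_{R,j}:E_{R,j}\to\Lambda^jT_R$. Its fibre is a successive extension of the functors
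$$(\Lambda^{r+j-i}T_R)\,H_{\Lambda^iR,x_1}\big(\tfrac{r-i}2\big),\qquad 0\le i<r.$$
In particular, the fibre sends weights $\le0$ to weights $\le-1$.
\item[(2)] Let $\sigma$ be tempered. Up to $O(q^{-m/2})$, the value $f_{R,j}(\sigma)$ is $\Tr(\Lambda^j\Theta_R)$ if $R(\sigma)$ has no geometric invariants, and is zero otherwise.
\end{itemize}
\end{lem}
\begin{proof}
The perverse sheaf $R\jmath_*\Ql\langle1\rangle$ has the subobject $\Ql\langle1\rangle$, with quotient the skyscraper $\Ql(-1/2)$ at $x_1$. Filter its external powers by the number $i$ of skyscraper factors, and take antisymmetric parts. The graded pieces are the displayed functors, now for all $i\ge0$. Those with $i>r$ vanish, and $\Lambda^rR$ is trivial. This gives (1).

For (2), the complex $R\Gamma_c(U,R(\sigma)\otimes R\jmath_*\Ql)$ has a single cohomology group $\widetilde H$, in degree one. There is an exact sequence
$$0\to H^1_c(U,R(\sigma))\to\widetilde H\to R(\sigma)_{x_1}(-1)\to H^2_c(U,R(\sigma))\to0.$$
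Divide the Frobenius eigenvalues on $\widetilde H$ by $q^{m/2}$. Then $r-\dim H^2_c$ of them have absolute value $q^{m/2}$, and the others have absolute value at most one. If $H^2_c=0$, the product of the large ones is $q^{mr/2}$. Now expand the $(r+j)$'th elementary symmetric function.
\end{proof}

\section{Good and bad sheaves}

We abbreviate $\theta:=\theta_{W,0}:E_{W,0}\to\mathrm{Id}$. A simple perverse sheaf $F$ on $\sB\times Z$ is \emph{bad} if $\Av(\theta_F)=0$, and \emph{good} otherwise. This is a geometric property. A complex is bad if all its constituents are. We write $\tau^{\mathrm g}K$ for the sum of the good isotypic components of $\tau K$. A functor is \emph{exact modulo bad sheaves} if it preserves bad complexes, and sends each perverse sheaf to a complex whose $\pH^i$ are bad for $i\ne0$.

\begin{thm}\label{good}
In {\rm (2)}, {\rm (4)} and {\rm (5)} below, $F$ is pure perverse of weight zero and of finite length.
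\begin{itemize}
\item[(1)] Hecke functors and operations in $Z$ preserve bad complexes.
\item[(2)] We have $[\tau^{\mathrm g}F]=\Pi[F]$.
\item[(3)] The functors $H_R$ and $H_{R,x_1}$ are exact modulo bad sheaves. So is $T_R$, if $R$ is a summand of $W$.
\item[(4)] If $R$ is a summand of $W$, then $\tau^{\mathrm g}(\Lambda^jT_R)F$ has finite length, and its class is $\Tr(\Lambda^j\Theta_R)\,\Pi[F]$.
\item[(5)] The functor $F\mapsto\tau^{\mathrm g}H_{\std}(F\boxtimes\Ql\langle1\rangle)$ is fully faithful on those $F$ whose constituents are all good.
\end{itemize}
\end{thm}
\begin{proof}
(1) Each functor $\Phi$ in question commutes with $\Av$ and with $\theta$. So if $F$ is simple and bad, then $\Av\theta$ vanishes on $\Phi F$. But $\Av\theta$ is a natural transformation between two $t$-exact functors. Hence it vanishes on the perverse cohomology sheaves of $\Phi F$, and on all their subquotients.

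(2) We may assume that $F$ is simple. By Lemma \ref{theta}(1), the image of $\Av(\theta_F)$ is $\tau\Av E_{W,0}F$. By Lemmas \ref{class} and \ref{theta}(2), the class of this image is $Af_{W,0}[F]=A\Pi[F]$. If $F$ is bad, this class is zero. As $A$ is asymptotically an isometry on the image of $\Pi$, we get $\Pi[F]=0$.

If $F$ is good, then $\pH^0(\theta_F)$ is nonzero, hence surjective. So $A\Pi[F]=[\Av F]$. Moreover $\Av$ kills no geometric constituent of $F$, so $\End(F)\to\End(\Av F)$ is injective. Since $\|A\|\le1+o(1)$, Lemma \ref{orth} shows that it is bijective. Hence $[F]$ and $[\Av F]$ have asymptotically equal norms. Thus $\|[F]\|\le\|\Pi[F]\|+o(1)$, which means that $\Pi[F]=[F]$.

(3) Sheaves killed by $\Av$ are bad, so the first statement follows from Lemma \ref{exact}. For the second, we may assume by (1) that $F$ is simple, good and of weight zero. By \eqref{const}, the complex $\Av T_RF$ lies in perverse degrees $0$ and $1$, its $\pH^1$ is pure of weight one, and its $\pH^0$ has weights $\le0$. The eigenvalue $p_{R,1}(\sigma)$ is $O(1)$ for regular $\sigma$, and $O(q^{m/2})$ for tempered $\sigma$. By (2), the trace function of $\Av T_RF$ therefore has norm $o(q^{m/2})$ on each open substack of finite type. By Lemma \ref{orth}, its $\pH^1$ vanishes.

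(4) By (3) and Lemma \ref{theta}(1), the fibre of $\theta_{R,j}$ on $F$ is, modulo bad sheaves, perverse of weights $\le-1$. Hence
$$\tau^{\mathrm g}(\Lambda^jT_R)F\cong\tau^{\mathrm g}E_{R,j}F.$$
Let $F'$ be the part of $\tau E_{R,j}F$ which is not killed by $\Av$. Then $\Av F'=\tau\Av E_{R,j}F$. The operator $Af_{R,j}$ is uniformly bounded, by Lemma \ref{theta}(2). So $F'$ has finite length, and $A[F']=Af_{R,j}[F]$. Applying $\Pi A^*$, we get $\Pi[F']=\Pi f_{R,j}[F]$. Now use (2) and Lemma \ref{theta}(2).

(5) As in (4), the class of the image of $F$ is, up to sign, the function
$$x\mapsto q^{-m/2}\Tr(\Frob_x|\sigma)\,\Pi[F]$$
on $U(k_m)$. A regular $\sigma$ is geometrically irreducible. So by \cite{De-Weil II}, the sum $q^{-m}\sum_x|\Tr(\Frob_x|\sigma)|^2$ tends to $1$, uniformly in $\sigma$. Thus the functor preserves inner products of classes. By Lemma \ref{orth}, it kills no constituent and preserves the dimensions of $\Hom$ spaces.
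\end{proof}

\section{The monodromy group of the family}

We now take $Z=\sB$, and view complexes on $\sB\times\sB$ as kernels. They are composed by
$$K\circ K':=\pr_{13!}(\pr_{12}^*K\otimes\pr_{23}^*K')\langle-d\rangle.$$
The unit is $\mathsf K_0:=\Delta_!\Ql\langle d\rangle$, where $\Delta$ is the diagonal. We identify trace functions of kernels with integral operators, scaled so that $\mathsf K_0$ gives the identity. The inner product of two such operators $\phi,\phi'$ is then $q^{-md}\Tr(\phi\phi'^*)$.

Put $\mathsf K_a:=T_V^a\mathsf K_0$. It has weights $\le0$, and $\mathsf K_a\circ\mathsf K_b=\mathsf K_{a+b}$. Composition with $\mathsf K_a$ on the left is $T_V^a$. Composition on the right is the same functor for $V^\vee$ in the second variable. So Theorem \ref{good} applies on either side, and we speak of sheaves which are good or bad on the left or on the right.

Let $\lambda=(\lambda_1,\dots,\lambda_s)$ be a list of partitions. Let $\mathsf K_\lambda$ be the result of applying to $\mathsf K_0$ the Schur functors $\lambda_i$ of the $T_{V_i}$. It is a summand of some $\mathsf K_a$. Let $s_\lambda(\Theta)$ be the product of the Schur functions $s_{\lambda_i}$ of the eigenvalues of the $\Theta_i$.

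\begin{lem}\label{Q}
For $i\neq0$, the sheaf $\pH^i\mathsf K_a$ is bad on both sides. The parts of $\tau\mathsf K_a$ which are good on the left and on the right coincide. This common part $Q_a$ has finite length, and its summand $Q_\lambda$ has class $s_\lambda(\Theta)\Pi$.
\end{lem}
\begin{proof}
The diagonal is an affine morphism, so $\mathsf K_0$ lies in perverse degrees $\ge0$. The bound $M_0=O(q^{m(d-1)})$ shows that the inertia stack of $\sY$ has dimension $d$. So the locus in $\sY$ where the automorphism group has dimension $e$ has dimension at most $d-e$, and its image under $\Delta$ has dimension at most $d-2e$. The stalks of $\mathsf K_0$ there lie in degrees $\le2e-d$. Hence $\mathsf K_0$ is perverse on $\sY\times\sY$.

On $\sY\times\sB$, the complex $\mathsf K_0$ is the extension by zero from $\sY\times\sY$. So it is perverse there too, and each constituent of $\tau\mathsf K_0$ which meets $\sY\times\sB$ meets $\sY\times\sY$. The sum of these constituents has class $I$, which equals $\Pi$ as a class by Theorem \ref{moments}(1). A simple sheaf which misses $\sY\times\sB$ is bad on the left, by Lemma \ref{harder} and Theorem \ref{good}(2).

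Thus, modulo sheaves which are bad on the left, $\mathsf K_0$ is perverse, and the good part of $\tau\mathsf K_0$ has class $\Pi$. By Theorem \ref{good}(3), $\mathsf K_a$ is then perverse modulo such sheaves. Repeated use of Theorem \ref{good}(4) computes the class of the good part for any product of exterior powers. The Jacobi--Trudi identity gives the class $s_\lambda(\Theta)\Pi$ for $\mathsf K_\lambda$.

The same argument applies on the right, and gives the same class. The two good parts are sums of isotypic components of $\tau\mathsf K_a$ with the same class, so they are equal by Lemma \ref{orth}.
\end{proof}

Write $\E_m$ for $\E$ over $k_m$. By Lemma \ref{orth},
\begin{equation}\label{hom}
n\,\E_m\big(s_\lambda(\Theta)\overline{s_\nu(\Theta)}\big)=\Tr(\Frob^m|\Hom(Q_\nu,Q_\lambda))+o(1).
\end{equation}

We next work modulo the complexes each of whose constituents is bad on at least one side. In this quotient, $\mathsf K_b$ is perverse of weights $\le0$, with weight zero quotient $Q_b$. The functors $\mathsf K_a\circ(-)\circ\mathsf K_c$ are exact there, and preserve upper bounds on weights. So the weight zero quotient of $\mathsf K_a\circ Q_b\circ\mathsf K_c$ is canonically $Q_{a+b+c}$. Hence each $\phi:Q_b\to Q_{b'}$ induces a morphism
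$$1_a\otimes\phi\otimes1_c:Q_{a+b+c}\to Q_{a+b'+c}.$$
This operation is functorial and associative. Let $\sC_0$ be the category whose objects are the $Q_a$, with all geometric morphisms.

\begin{lem}\label{inter}
For $\phi:Q_a\to Q_b$ and $\psi:Q_c\to Q_e$, we have
$$(\phi\otimes1_e)(1_a\otimes\psi)=(1_b\otimes\psi)(\phi\otimes1_c).$$
Thus $\sC_0$ is a monoidal category.
\end{lem}
\begin{proof}
It suffices to check this on an open substack of finite type which meets all constituents involved. In all compositions we may then restrict the middle variable to a large open substack of finite type, without changing those in which one factor is a $\mathsf K_i$. Composition then makes sense for arbitrary kernels, and preserves upper bounds on weights.

Let $v_b:{}^p\tau_{\le0}\mathsf K_b\to Q_b$ be the natural map from the perverse truncation. The obstruction to extending it to $\mathsf K_b$ lies in $\Hom({}^p\tau_{\ge1}\mathsf K_b,Q_b[1])$, which has weights $\ge1$ by \cite[5.1.15]{BBD}. So $v_b$ extends to a geometric morphism $u_b:\mathsf K_b\to Q_b$ of weight zero. Choose such an extension for each index.

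We claim that the map
$$\iota:Q_{b+e}\to\tau(Q_b\circ Q_e)$$
induced by $u_b\circ u_e$ is injective. Indeed, $\mathsf K_b\circ u_e$ identifies $Q_{b+e}$ with the part of $\tau(\mathsf K_b\circ Q_e)$ which is good on the left. By Lemma \ref{Q}, the complex ${}^p\tau_{\ge1}\mathsf K_b$ is bad on the left. The fibre of $v_b$ is an extension of complexes which are bad on the left and of a perverse sheaf of weights $\le-1$. Composition with $Q_e$ on the right preserves badness on the left, by Theorem \ref{good}(1), and it preserves weights $\le-1$. So $u_b\circ Q_e$ is injective on that part, which proves the claim.

By their definitions, both sides of the asserted identity, followed by $\iota$, are the map induced by $(\phi u_a)\circ(\psi u_c)$. Hence they are equal.
\end{proof}

The groups $S_a$ act on the $Q_a$, but the resulting symmetries need not be natural for all morphisms of $\sC_0$. We therefore pass to a subcategory.

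\begin{lem}\label{sym}
There is a monoidal subcategory $\sC_1\subset\sC_0$, with the same objects, which contains the permutations and the endomorphisms of $Q_1$ coming from $\End_{\SL_n}(V)$, and which the permutations make symmetric. Restricting the first variable to any one component of $\sB$ identifies the morphisms of $\sC_1$ with all morphisms between the restricted sheaves. In particular,
$$\dim\Hom_{\sC_1}=\tfrac1n\dim\Hom_{\sC_0}.$$
\end{lem}
\begin{proof}
Let $\mathsf H_R$ be the kernel of $H_R$, on $\sB\times\sB\times U$, shifted by $\langle1\rangle$. Fusion gives isomorphisms $\mathsf H_R\circ\mathsf K_a\cong\mathsf K_a\circ\mathsf H_R$. They are natural in $R$, multiplicative in $R$ and in $a$, and the identity for trivial $R$. In our quotient category, they induce isomorphisms of weight zero quotients
$$\mathsf H_R\circ Q_a\cong Q_a\circ\mathsf H_R.$$
Call a pair $(\phi',\phi)$ of morphisms $Q_a\to Q_b$ \emph{compatible with $R$} if $\mathsf H_R\circ\phi'$ corresponds to $\phi\circ\mathsf H_R$. This property passes to summands and direct sums of representations. If $(\phi'',\phi')$ is compatible with $R$ and $(\phi',\phi)$ with $R'$, then $(\phi'',\phi)$ is compatible with $R'\otimes R$.

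By Theorem \ref{good}(5), for each $\phi$ there is a unique $\alpha(\phi)$ such that $(\alpha(\phi),\phi)$ is compatible with $\std$. [As in Lemma \ref{Q}, the parts of $\tau(\mathsf H_{\std}\circ\mathsf K_a)$ which are good on the left and on the right have the same class, so they coincide.] Uniqueness and multiplicativity in $a$ show that $\alpha$ respects composition and tensor product. It fixes the permutations and $\End_{\SL_n}(V)$. Since $\std^{\otimes n}$ contains the trivial representation, $\alpha^n=1$.

Let $\sC_1$ consist of the morphisms fixed by $\alpha$. For such a $\phi$, the pair $(\phi,\phi)$ is compatible with every tensor power of $\std$, hence with $V$. Pushing forward along $U$, we see that the cyclic permutations carry $1_1\otimes\phi$ to $\phi\otimes1_1$. So $\sC_1$ is symmetric.

Finally, $\Hom(Q_a,Q_b)$ is the direct sum of $n$ spaces, one for each component of the first variable. Because $H_{\std}$ changes the degree by one, $\alpha$ permutes these cyclically. As $\alpha^n=1$, the fixed space projects isomorphically onto each of them.
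\end{proof}

\begin{thm}\label{group}
There are integers $N_i$ and a reductive group $\Gamma\subset\prod_i\GL(N_i,\C)$ with the following properties. Outside a set of measure $o(1)$, each $\Theta_i$ has size $N_i$. Integrating only outside this set, we have, for every algebraic representation $\rho$ of $\prod_i\GL(N_i)$,
$$\dim\rho^\Gamma=\limsup_m|\E_m\Tr\rho(\Theta_1,\dots,\Theta_s)|.$$
\end{thm}
\begin{proof}
Let $\sC$ be obtained from $\sC_1$ by adjoining direct sums and summands. By Lemma \ref{sym}, its endomorphism algebras are finite dimensional and semisimple. So $\sC$ is a semisimple abelian symmetric monoidal category. By \eqref{hom},
\begin{equation}\label{homC}
\dim\Hom_\sC(Q_\nu,Q_\lambda)=\limsup_m\big|\E_m\big(s_\lambda(\Theta)\overline{s_\nu(\Theta)}\big)\big|.
\end{equation}
In particular the unit object is simple. Write $Q_1=\bigoplus\mathsf V_i$, according to the decomposition of $V$.

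The size of $\Theta_i$ is bounded. So there is a largest $N_i$ for which $\mathsf L_i:=\Lambda^{N_i}\mathsf V_i$ is nonzero. If $\Theta_i$ has size $j$, then $|\Tr\Lambda^j\Theta_i|=1$. So by \eqref{hom}, the sizes larger than $N_i$ have measure $o(1)$. Then \eqref{homC} gives $\End_\sC(\mathsf L_i)=\C$. Hence the geometric endomorphisms of the sheaf $\mathsf L_i$ are spanned by the $n$ projectors onto components, which Frobenius fixes. By \eqref{hom}, $\E_m|\Tr\Lambda^{N_i}\Theta_i|^2\to1$. This proves the first property.

Put $N:=\sum N_i$ and $\mathsf L:=\bigotimes\mathsf L_i=\Lambda^NQ_1$. We claim that tensoring with $\mathsf L$ is fully faithful. It preserves dimensions of $\Hom$ spaces, by \eqref{homC}. If it were not faithful, it would kill a nonzero Frobenius-stable subsheaf $F$ of some $Q_a$. By Theorem \ref{good}(4), the class $[F]$ would then vanish on the part of the spectrum where all sizes are $N_i$. But $[Q_a]$ is concentrated on that part, and $\langle[F],[Q_a]\rangle$ does not tend to zero. This proves the claim.

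Since $\Lambda^{N+1}Q_1=0$, Schur--Weyl duality gives a symmetric tensor functor from the polynomial representations of $\GL(N)$ to $\sC$. It sends the standard representation to $Q_1$, and the determinant to $\mathsf L$. Formally invert these two objects. By the claim, $\sC$ is a full subcategory of $\sC[\mathsf L^{-1}]$, and the latter is still semisimple. Each of its objects is a summand of the image of a representation of $\GL(N)$. So each object has a dual, and is killed by some exterior power. By \cite[7.1]{De-CT}, $\sC[\mathsf L^{-1}]$ is the category of representations of a group $\Gamma$, which is reductive by semisimplicity. It acts faithfully on $\bigoplus\mathsf V_i$, and $\mathsf V_i$ has dimension $N_i$. The second property now follows from \eqref{hom}.
\end{proof}

\section{Exact determination of the root number distribution}

In this section $n=2$. Suppose that $\fn=\fm$, or that $\fn=\fm+x$ for a rational point $x$ outside $\fm$. Let $w_\fm$ be the Atkin--Lehner involution of $\sB(k)$ at $\fm$. Its eigenvalue on a newform is the product of the local root numbers at the places of $\fm$, cf. \cite{Sch}. So the next theorem contains Theorem \ref{main}(3).

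\begin{thm}\label{sign}
The trace of $w_\fm$ on the newforms of level $\fn$ is $O(q^{d-1/2})$.
\end{thm}
\begin{proof}
The projector $I$ exceeds the projector onto the newforms by a projector of rank $O(q^{d-1/2})$. So it suffices to bound the number of fixed points $(\PP(E),\lambda)$ of $w_\fm$ in $\sY(k)$. The points where the slopes of $E$ differ by more than one lie in a closed substack of smaller dimension. As $M_0=O(q^{d-1})$, there are $O(q^{d-1})$ of them. There remain $O(q^c)$ bundles $\PP(E)$, where $c$ denotes a constant depending only on $g$, not always the same. Fix one, with $\deg E\in\{0,1\}$.

A fixed point gives a map $\gamma:E\to E\otimes L$ whose determinant has divisor $\fm$, whose trace vanishes on $\fm$, and which determines $\lambda|_\fm$. There are $O(1)$ choices of $L$, as $L^2\cong\sO(\fm)$. Since $\deg L<\deg\fm$, the trace of $\gamma$ is zero. So $\gamma$ lies in the cone of traceless maps whose determinant lies in a given line. This cone has bounded degree, and its nilpotent elements are cut out by one further equation.

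A nonzero nilpotent map is given by a line subbundle $M\subset E$, of degree $-t$ say, and a map $E/M\to M\otimes L$. These depend on at most $2t+c$ and $\deg L-2t+1$ parameters respectively. So the cone has dimension at most $\deg L+c$. There are at most $q+1$ choices of $\lambda$ at $x$. Hence the remaining fixed points number $O(q^{\deg\fn/2+c})$, which is $O(q^{d-1})$ because $d=\deg\fn+3g-3$ and $\deg\fn$ is large.
\end{proof}

\section{Identifying the group}

For a subgroup $\Gamma'\subset\GL(N,\C)$, let $M_8(\Gamma')$ be the dimension of the commutant of $\Gamma'$ on $(\C^N)^{\otimes4}$. We use the following theorem of Guralnick and Tiep \cite[Theorem 1.4]{GT}, which was conjectured by Larsen, and which rests on the classification of finite simple groups.

\begin{thm}\label{GT}
Let $N>6$, and let $\sG$ be $\GL(N)$, $\Or(N)$ or $\Sp(N)$. Let $\Gamma'\subset\sG$ be a closed subgroup with reductive identity component. If $M_8(\Gamma')=M_8(\sG)$, then $\Gamma'$ contains $[\sG,\sG]$.
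\end{thm}

Let $\sG_i$ be the complexification of $K_i$.

\begin{thm}\label{big}
After conjugation, $\Gamma$ contains $\prod_i[\sG_i,\sG_i]$.
\end{thm}
\begin{proof}
Let $\Gamma_i$ be the image of $\Gamma$ in $\GL(N_i)$. We compare Theorems \ref{moments} and \ref{group}. The moment of order $300$ gives $N_i^{300}\ge150!>7^{300}$, so $N_i\ge8$. The second absolute moment shows that $\Gamma_i$ is irreducible. If $V_i$ is self dual, the limits of $\E_m(\Tr\Theta_i)^2$ and $\E_m\Tr(\Theta_i^2)$ show that $\Gamma_i$ fixes a nonzero bilinear form. This form is symmetric if $V_i$ is symplectic, and alternating if $V_i$ is orthogonal. Thus in all cases $\Gamma_i\subset\sG_i$, after conjugation.

We have $M_8(\Gamma_i)=105$ in the self dual cases, and $M_8(\Gamma_i)=24$ otherwise. As $N_i\ge8$, this is $M_8(\sG_i)$. By Theorem \ref{GT}, $\Gamma_i$ contains $[\sG_i,\sG_i]$.

Let $\mathfrak g_i$ be the Lie algebra of $[\sG_i,\sG_i]$. It is a nontrivial irreducible $\Gamma$-submodule of $\End(\mathsf V_i)$. For $i\ne j$ we have
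$$\dim\Hom_\Gamma(\End\mathsf V_i,\End\mathsf V_j)=\lim_m\E_m\big(|\Tr\Theta_i|^2|\Tr\Theta_j|^2\big)=1.$$
So the $\mathfrak g_i$ are pairwise non-isomorphic $\Gamma$-modules. The derived algebra of $\mathrm{Lie}(\Gamma)$ is a submodule of $\bigoplus\mathfrak g_i$ which maps onto each summand. It is therefore the whole sum.
\end{proof}

\begin{cor}\label{limit}
With the $\xi_i$ as in Theorem \ref{main}(2), we have $\E_m\prod_i\xi_i(\Theta_i)\to0$.
\end{cor}
\begin{proof}
Say that $\xi_1$ has degree greater than one, and write $N=N_1$. Let $\nu$ be any weak limit of the complex measures
$$f\mapsto\E_m\Big(f(\Theta_1)\prod_{i>1}\xi_i(\Theta_i)\Big)$$
on the conjugacy classes of $K_1$. We must show that $\nu(\xi_1)=0$. For a dominant weight $\lambda$ of $\GL(N)$, let $s_\lambda$ be the corresponding character. Each $\xi_i$ is the restriction of a virtual character of $\GL(N_i)$. So by Theorems \ref{group} and \ref{big}, $\nu(s_\lambda)=0$ unless the representation $\lambda$ has a vector fixed by $[\sG_1,\sG_1]$. This settles the unitary case.

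In the other cases, call $\lambda$ \emph{special} if there is such a vector. For $\SO(N)$, this means that all entries of $\lambda$ have the same parity. For $\Sp(N)$, it means that $\lambda_{2j-1}=\lambda_{2j}$ for all $j$. In both cases the fixed space is a line. Since the trace is real on $K_1$, Pieri's rule gives, for every dominant $\kappa$,
$$\sum_j\nu(s_{\kappa+e_j})=\sum_j\nu(s_{\kappa-e_j}),$$
where the $e_j$ are the standard weights and only dominant terms are kept.

In the orthogonal case, suppose that $\lambda$ and $\lambda+2e_j$ are special, and take $\kappa=\lambda+e_j$. We get $\nu(s_{\lambda+2e_j})=\nu(s_\lambda)$. In the symplectic case, $\kappa=\lambda+e_{2j-1}$ likewise gives $\nu(s_{\lambda+e_{2j-1}+e_{2j}})=\nu(s_\lambda)$. So for special $\lambda$, the value $\nu(s_\lambda)$ depends only on the parity of the entries in the first case, and is constant in the second. Hence $\nu$ is Haar measure times a linear combination of $1$ and $\det$, and $\nu(\xi_1)=0$.
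\end{proof}

It remains to pass from $m\to\infty$ to a uniform estimate for $m=1$. Let $P$ be a polynomial in the $\Tr\Lambda^j\Theta_i$ and their complex conjugates.

\begin{lem}\label{unif}
If $\E_mP\to0$, then $\E_1P=O_P(q^{-1/2})$, uniformly in $k$, $X$ and $\fn$.
\end{lem}
\begin{proof}
Let $\widetilde P$ be the same polynomial in the Hecke operators $f_{V_i,j}$ and their adjoints $f_{V_i^\vee,j}$. Put $S(m):=\Tr(Ih\widetilde P)$, computed over $k_m$. The errors in Lemma \ref{theta}(2) are uniform. So that lemma, \eqref{h} and Theorem \ref{moments}(1) give, uniformly,
$$S(m)/(nq^{md})=\E_mP+O_P(q^{-m/2}).$$

Write $\sY=[Y/J]$, with $Y$ an algebraic space and $J$ a connected affine group, by adding a deep level structure. Every representation of $\SL_n$ is a summand of a sum of tensor powers of $\std$, and the Hecke correspondence for $\std$ carries the constant sheaf. So by the Lefschetz formula, $\#J(k_m)S(m)$ is a fixed linear combination of traces of $\Frob^m$ on Tate twists of summands of the compactly supported cohomology, with constant coefficients, of finitely many algebraic spaces. For given $g$ and $\deg\fn$, these spaces are geometric fibres of finitely many morphisms of finite type over $\Z$. Their Betti numbers are therefore uniformly bounded. [Two values of $\ell$ cover all characteristics.]

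Thus $\#J(k_m)S(m)=\sum c_i\alpha_i^m$, where the $\alpha_i$ are distinct Weil numbers of integer weight and $\sum|c_i|=O_P(1)$. By hypothesis this sum is $o(q^{m(d+\dim J)})$. So every $\alpha_i$ with $c_i\ne0$ has absolute value at most $q^{d+\dim J-1/2}$. Now take $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{unif} to $|\Tr\Lambda^j\Theta_i|^2$ for $j>N_i$, and to $1-|\Tr\Lambda^{N_i}\Theta_i|^2$. We find that the set where some $\Theta_i$ has size other than $N_i$ has measure $O(q^{-1/2})$. With Theorem \ref{moments}(1) and the bound on oldforms, this gives (1). Outside that set, $\prod\xi_i(\Theta_i)$ is a polynomial $P$ as above. So (2) follows from Corollary \ref{limit} and Lemma \ref{unif}. Statement (3) was proved in Theorem \ref{sign}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{brumer}]
Take $X=\PP^1$ and $\fn=\fm+\infty$. By Drinfeld \cite{Dr}, the $L$-function of $J_0(\fm)$ is a product of $\dim J_0(\fm)$ standard $L$-functions, one for each member of an eigenbasis of the cusp forms of level $\fn$ which are Steinberg at $\infty$. Orders of vanishing are bounded, so the oldforms are negligible. The newforms in question are those with $w_\infty=-1$. They make up half of $\sF$, because twisting by $(-1)^{\deg}$ changes the sign of $w_\infty$. By Corollary \ref{gl2}, almost all of them have central order at most one. The sum of their root numbers is half the trace of $w_\fn-w_\fm$ on the newforms, which is $O(q^{d-1/2})$ by Theorem \ref{sign}. So asymptotically half of them have central order one.
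\end{proof}

\begin{thebibliography}{De-Weil II}

\bibitem[BCL]{BCL} Baluyot, S., Chandee, V. and Li, X., Low-lying zeros of a large orthogonal family of automorphic $L$-functions, arXiv:2310.07606.

\bibitem[Be]{Be} Beilinson, A., On the derived category of perverse sheaves, in: $K$-theory, Arithmetic and Geometry, Lecture Notes in Math. 1289, Springer, 1987, 27--41.

\bibitem[BBD]{BBD} Beilinson, A., Bernstein, J. and Deligne, P., Faisceaux pervers, Ast\'erisque 100 (1982).

\bibitem[Ber]{Ber} Beraldo, D., On the geometric Ramanujan conjecture, preprint, 2021.

\bibitem[BGMRR]{BGMRR} Bezrukavnikov, R., Gaitsgory, D., Mirkovi\'c, I., Riche, S. and Rider, L., An Iwahori--Whittaker model for the Satake category, J. \'Ec. polytech. Math. 6 (2019), 707--735.

\bibitem[Br]{Br} Brumer, A., The rank of $J_0(N)$, Ast\'erisque 228 (1995), 41--68.

\bibitem[CLM]{CLM} Chandee, V., Li, X. and Milinovich, M. B., One-level densities of large even and odd orthogonal families of automorphic $L$-functions, arXiv:2605.17012.

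\bibitem[De-CT]{De-CT} Deligne, P., Cat\'egories tannakiennes, in: The Grothendieck Festschrift II, Birkh\"auser, 1990, 111--195.

\bibitem[De-Weil II]{De-Weil II} Deligne, P., La conjecture de Weil II, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[Dr]{Dr} Drinfeld, V. G., Elliptic modules, Mat. Sb. 94 (1974), 594--627.

\bibitem[FR]{FR} F{\ae}rgeman, J. and Raskin, S., Non-vanishing of geometric Whittaker coefficients for reductive groups, arXiv:2207.02955.

\bibitem[FFK]{FFK} Forey, A., Fres\'an, J. and Kowalski, E., Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution, arXiv:2109.11961.

\bibitem[FGV]{FGV} Frenkel, E., Gaitsgory, D. and Vilonen, K., On the geometric Langlands conjecture, J. Amer. Math. Soc. 15 (2002), 367--417.

\bibitem[GL]{GL} Gabber, O. and Loeser, F., Faisceaux pervers $\ell$-adiques sur un tore, Duke Math. J. 83 (1996), 501--606.

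\bibitem[Ga]{Ga} Gaitsgory, D., On a vanishing conjecture appearing in the geometric Langlands correspondence, Ann. of Math. 160 (2004), 617--682.

\bibitem[GT]{GT} Guralnick, R. M. and Tiep, P. H., Decompositions of small tensor powers and Larsen's conjecture, Represent. Theory 9 (2005), 138--208.

\bibitem[Ha]{Ha} Harder, G., Chevalley groups over function fields and automorphic forms, Ann. of Math. 100 (1974), 249--306.

\bibitem[ILS]{ILS} Iwaniec, H., Luo, W. and Sarnak, P., Low lying zeros of families of $L$-functions, Publ. Math. IH\'ES 91 (2000), 55--131.

\bibitem[JPSS]{JPSS} Jacquet, H., Piatetski-Shapiro, I. and Shalika, J., Conducteur des repr\'esentations du groupe lin\'eaire, Math. Ann. 256 (1981), 199--214.

\bibitem[Ka-CE]{Ka-CE} Katz, N., Convolution and Equidistribution, Annals of Mathematics Studies 180, Princeton Univ. Press, 2012.

\bibitem[Ka-MMP]{Ka-MMP} Katz, N., Moments, Monodromy, and Perversity, Annals of Mathematics Studies 159, Princeton Univ. Press, 2005.

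\bibitem[Ka-Sar1]{Ka-Sar1} Katz, N. and Sarnak, P., Random Matrices, Frobenius Eigenvalues, and Monodromy, Colloquium Publications 45, Amer. Math. Soc., 1999.

\bibitem[Ka-Sar2]{Ka-Sar2} Katz, N. and Sarnak, P., Zeroes of zeta functions and symmetry, Bull. Amer. Math. Soc. 36 (1999), 1--26.

\bibitem[La]{La} Lafforgue, L., Chtoucas de Drinfeld et correspondance de Langlands, Invent. Math. 147 (2002), 1--241.

\bibitem[La-V]{La-V} Lafforgue, V., Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale, J. Amer. Math. Soc. 31 (2018), 719--891.

\bibitem[LO]{LO} Laszlo, Y. and Olsson, M., Perverse $t$-structure on Artin stacks, Math. Z. 261 (2009), 737--748.

\bibitem[Mac]{Mac} Macdonald, I. G., Spherical Functions on a Group of $p$-adic Type, Ramanujan Institute, Madras, 1971.

\bibitem[MV]{MV} Mirkovi\'c, I. and Vilonen, K., Geometric Langlands duality and representations of algebraic groups over commutative rings, Ann. of Math. 166 (2007), 95--143.

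\bibitem[MW1]{MW1} M{\oe}glin, C. and Waldspurger, J.-L., Spectral Decomposition and Eisenstein Series, Cambridge Univ. Press, 1995.

\bibitem[MW2]{MW2} M{\oe}glin, C. and Waldspurger, J.-L., Le spectre r\'esiduel de $\GL(n)$, Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 605--674.

\bibitem[Re]{Re} Reeder, M., Old forms on $\GL_n$, Amer. J. Math. 113 (1991), 911--930.

\bibitem[SST]{SST} Sarnak, P., Shin, S. W. and Templier, N., Families of $L$-functions and their symmetry, in: Families of Automorphic Forms and the Trace Formula, Springer, 2016, 531--578.

\bibitem[Sa-T]{Sa-T} Sawin, W. and Templier, N., On the Ramanujan conjecture for automorphic forms over function fields I. Geometry, J. Amer. Math. Soc. 34 (2021), 653--746.

\bibitem[Sch]{Sch} Schmidt, R., Some remarks on local newforms for $\GL(2)$, J. Ramanujan Math. Soc. 17 (2002), 115--147.

\bibitem[Sh-T]{Sh-T} Shin, S. W. and Templier, N., Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions, Invent. Math. 203 (2016), 1--177.

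\bibitem[Sun1]{Sun1} Sun, S., $L$-series of Artin stacks over finite fields, Algebra Number Theory 6 (2012), 47--122.

\bibitem[Sun2]{Sun2} Sun, S., Decomposition theorem for perverse sheaves on Artin stacks over finite fields, Duke Math. J. 161 (2012), 2297--2310.

\end{thebibliography}
\end{document}
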